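\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ass}[thm]{Assumption}
\newtheorem{Def}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}

\begin{document}

\title[Lifetime of quasi-stationary states]{Algebraic lifetime of quasi-stationary states in mean-field particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
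A Hamiltonian system of $N$ particles, sampled from a stable steady state of the Vlasov equation, is expected to stay near that state for a time growing as a power of $N$. Caglioti and Rousset proved this for spatially homogeneous states. We prove it for all energy-Casimir stable states of analytic potentials on the torus, homogeneous or not. For the Hamiltonian mean-field model we reach times $N^{\alpha}$ for every $\alpha<1/4$. We also obtain an algebraic lifetime for King models and polytropes under gravity with a vanishing softening length. On the torus, if speeds are bounded and an extremely weak noise is present, every $\alpha<1$ is allowed, which matches the relaxation time predicted by kinetic theory. The proofs rest on a dual equation and a weighted $L^2$ functional which it conserves. They show that, for general initial data, the Casimir constraints survive long after the usual mean-field estimates break down.
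\end{abstract}

\maketitle

\section{Introduction}

Consider $N$ particles $Z_i=(X_i,P_i)$ in the phase space $M=D\times\R^d$, where $D$ is $\T^d=(\R/2\pi\mathbb{Z})^d$ or $\R^d$. They move according to
\begin{equation}\label{eq:particles}
\begin{gathered}
\diff X_i=v(P_i)\diff t,\qquad \diff P_i=E^N(t,X_i)\diff t+\sigma\diff B_i,\\
E^N(t,x)=\frac1N\sum_{j=1}^N F(x-X_j(t)).
\end{gathered}
\end{equation}
Here $F=-\nabla W$ for an even potential $W$, and $v=\nabla k$. The kinetic energy $k$ is either Newtonian, $k(p)=|p|^2/2$, or relativistic, $k(p)=\sqrt{1+|p|^2}-1$. Our main concern is the Hamiltonian case $\sigma=0$, but we also allow a very weak noise, given by independent Brownian motions $B_i$. The initial data are independent with density $f_0$.

When $\sigma=0$, the empirical measure $\mu^N_t=\frac1N\sum_i\delta_{Z_i(t)}$ converges to the solution of the Vlasov equation
\begin{equation}\label{eq:vlasov}
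\partial_t f+v\cdot\nabla_x f+(F\ast\rho_f)\cdot\nabla_p f=0,\qquad \rho_f=\int_{\R^d} f\diff p.
\end{equation}
The classical estimates \cite{BH,Dob} contain a factor $e^{Ct}$, so they stop at $t\approx\log N$. Near an unstable equilibrium the approximation can really fail on this time scale \cite{HKN}.

Simulations and formal kinetic theory describe what happens later \cite{BT,CDR,YBBDR}. The system settles near a stable steady state of \eqref{eq:vlasov}, called a \emph{quasi-stationary state}, and thermalizes only after a time which grows as a power of $N$. The Lenard--Balescu theory predicts a time of order $N$, and longer times in some degenerate situations. The problem studied here is to prove such an algebraic lower bound on the lifetime.

Caglioti and Rousset \cite{CR1,CR2} did so for classes of spatially homogeneous states, obtaining in particular the time $N^{1/8}$. The states which motivated the question, namely galaxies, are inhomogeneous. So are the magnetized states of the Hamiltonian mean-field (HMF) model \cite{AR}, where $D=\T$, $k$ is Newtonian and $W(x)=-\cos x$. For inhomogeneous states other than thermal equilibria, we know of no earlier algebraic bound.

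\subsection{Main results}
Equation \eqref{eq:vlasov} conserves the energy
$$
\cH(\mu)=\int_M k(p)\diff\mu(z)+\frac12\iint_{M\times M}W(x-x')\diff\mu(z)\diff\mu(z')
$$
and the Casimirs, that is, the integrals of functions of $f$. Weak limits can decrease convex Casimirs, so we introduce
\begin{align*}
\cR(f_0)&=\Big\{\text{probability densities } g:\ \int_M (g-s)_+\diff z\le\int_M (f_0-s)_+\diff z\ \text{ for all } s\ge0\Big\},\\
\Sigma(f_0)&=\{g\in\cR(f_0):\ \cH(g)\le\cH(f_0)\}.
\end{align*}
Let $\Gamma(f_0)$ be the connected component of $f_0$ in $\Sigma(f_0)$ for the narrow topology, which is metrized by the distance $\dd$ in \eqref{eq:dist}. On the torus, we call $f_0$ \emph{energy-Casimir stable} if its spatial translates form a relatively open subset of $\Sigma(f_0)$. In other words, $f_0$ is a strict local minimizer of $\cH$ on $\cR(f_0)$, up to translations. In that case $\Gamma(f_0)$ consists exactly of these translates.

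Two parameters enter the exponents. We put $\iota=1$ for Newtonian and $\iota=0$ for relativistic particles. We put $q=0$ if $W$ is a trigonometric polynomial on $\T^d$, $q=d$ for other potentials on $\T^d$, and $q=3d$ if $D=\R^d$.

\begin{thm}[lifetime]\label{thm:lifetime}
Let $D=\T^d$ and let Assumptions \ref{ass:W} and \ref{ass:f} hold. Let $\alpha>0$ and suppose that either
\begin{itemize}
\item[(a)] $\sigma=0$ and $\alpha<\frac{1}{q+3+\iota}$, or
\item[(b)] $0<\sigma=\sigma_N\le N^{-1/2}$, $\log(1/\sigma_N)=N^{o(1)}$ and $\alpha<\frac1{1+\iota}$.
\end{itemize}
Then, as $N\to\infty$,
$$
\sup_{0\le t\le N^\alpha}\dd\big(\mu^N_t,\Gamma(f_0)\big)\to0\quad\text{in probability}.
$$
In particular, every energy-Casimir stable state persists, up to translations, until time $N^\alpha$.
\end{thm}

For the HMF model, part (a) gives every $\alpha<1/4$. It applies to the monotone magnetized states which satisfy the stability criterion of \cite{LLM,Oga}; see Lemma \ref{lem:HMF}. For relativistic particles, part (b) gives every $\alpha<1$, even with a noise as weak as $\sigma=\exp(-(\log N)^{100})$. The theorem does not require $f_0$ to be stationary, so it also bounds the thermalization time far from equilibrium. For instance, no state whose maximum exceeds $\|f_0\|_{L^\infty}$ can be approached before time $N^\alpha$.

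The next result concerns stellar systems with the Plummer potential
$$
W_\varepsilon(x)=-\frac{1}{4\pi\sqrt{|x|^2+\varepsilon^2}},\qquad x\in\R^3 .
$$
The steady state belongs to the true Newtonian potential $W_0$.

\begin{thm}[galaxies]\label{thm:galaxy}
Let $f_0$ be a spherical model as in Assumption \ref{ass:galaxy}, for instance a King model or a polytrope. Let $\alpha,\gamma>0$ satisfy $15\alpha+24\gamma<1$. Consider \eqref{eq:particles} in $\R^3$ with Newtonian $k$, $\sigma=0$, $W=W_\varepsilon$ and $\varepsilon=N^{-\gamma}$. Then
$$
\sup_{0\le t\le N^\alpha}\ \inf_{y\in\R^3}\dd\big(\mu^N_t,f_0(\cdot-y,\cdot)\big)\to0\quad\text{in probability}.
$$
\end{thm}

A related duality argument appears in the work of Carrillo and Skrzeczkowski \cite{CS} on the Stein gradient descent method, which develops the approach of \cite{CR1,CR2}. They test the error against the solution of a dual equation driven by the particles themselves. They then control this solution by an $L^2$ functional, weighted by the equilibrium, which does not grow under the linearized dual flow. This removes the exponential factor from the stability estimate.

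Our functional has a different weight, and no linearization is needed. Let $f^N_t$ solve the \emph{linear} equation driven by the field of the particles,
\begin{equation}\label{eq:linear}
\partial_t f^N+v\cdot\nabla_x f^N+E^N\cdot\nabla_p f^N=\frac{\sigma^2}{2}\Delta_p f^N,\qquad f^N_0=f_0 .
\end{equation}
This random density always belongs to $\cR(f_0)$. Take $\sigma=0$, fix a time $t$ and a test function $\psi$, and solve the dual problem
\begin{equation}\label{eq:dual}
\partial_s\varphi+v\cdot\nabla_x\varphi+E^N\cdot\nabla_p\varphi=0,\qquad\varphi(t,\cdot)=\psi .
\end{equation}
With $\cQ_g(\varphi)=\int_M\varphi^2g\diff z$, the method of characteristics gives
\begin{equation}\label{eq:duality}
\int_M\psi\diff(\mu^N_t-f^N_t)=\int_M\varphi(0,\cdot)\diff(\mu^N_0-f_0),\qquad
\cQ_{f_0}(\varphi(0,\cdot))=\cQ_{f^N_t}(\psi).
\end{equation}
If $\varphi(0,\cdot)$ were independent of the initial sample, the second identity would bound the variance of the first expression by $\cQ_{f^N_t}(\psi)/N$ for all times. In fact $\varphi(0,\cdot)$ depends on the sample, but only through $E^N$, and it suffices to know $E^N$ up to an error $e^{-Ct}$. By analyticity, this takes a number of bits which is polynomial in $t$. That number is the quantity $I$ below.

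\begin{thm}[weighted estimate]\label{thm:weighted}
Let Assumptions \ref{ass:W} and \ref{ass:f} hold, and let $N\ge3$ and $\log N\le T\le N$. Consider one of the following cases.
\begin{itemize}
\item[(a)] $\sigma=0$ and, if $D=\R^d$, $f_0$ is supported in $\{|x|\le T^2\}$. Put $I=T^{q+3+\iota}$.
\item[(b)] $D=\T^d$, $0<\sigma\le N^{-1/2}$ and $\log(N/\sigma)\le T$. Put $I=T^{1+\iota}(\log(N/\sigma))^{q+2}$.
\end{itemize}
Then, for all $\lambda\in(0,1]$ and all $\psi:M\to[-1,1]$ with $\Lip\psi\le N$,
\begin{equation}\label{eq:weighted}
\EE\sup_{0\le t\le T}\left(\Big|\int_M\psi\diff(\mu^N_t-f^N_t)\Big|-\lambda\,\cQ_{f^N_t}(\psi)\right)_+\le\frac{C\,I}{\lambda N}.
\end{equation}
The constant $C$ depends only on $d$, $W$ and the number $c_0$ in Assumption \ref{ass:f}.
\end{thm}

Take $\lambda=(I/N)^{1/2}$ and let $\psi$ be the real or imaginary part of $e^{-i\xi\cdot z}/(1+|\xi|)$. We obtain the following bound on Fourier transforms, which is trivial if $I>N$:
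\begin{equation}\label{eq:fourier}
\EE\sup_{0\le t\le T}\big|\widehat{\mu^N_t}(\xi)-\widehat{f^N_t}(\xi)\big|\le C(1+|\xi|)\sqrt{I/N}.
\end{equation}
The weight in \eqref{eq:weighted} also gives information on small scales. If $\psi$ is supported in a set of volume $V$, then $\cQ_{f^N_t}(\psi)\le\|f_0\|_{L^\infty}V$, and the error is $o(V)$ as soon as $V\gg I/N$.

These results have limitations. We need analytic forces, and we do not treat states which are only linearly stable. The exponents for $\sigma=0$ are not expected to be optimal. We reach the predicted exponent $1$ only with noise and bounded speeds, and we prove no upper bound on the lifetime.

Algebraic times have been reached in other settings, by Duerinckx and Saint-Raymond \cite{DSR} near thermal equilibrium and by Bodineau and Le Bris \cite{BLB} for a tagged particle in a free gas. The mean-field limits with a vanishing cut-off in \cite{HJ,LP} allow a much smaller softening than Theorem \ref{thm:galaxy}, but concern fixed time intervals. Several of our tools also come from elsewhere. Holding \cite{Hol} used a law of large numbers that is uniform over force fields to prove propagation of chaos for rough kernels, with fixed noise and time horizon. The entropy bound for analytic functions goes back to Kolmogorov and Tikhomirov \cite{KT}. Paying for dependence on a sample by a description length is standard in adaptive data analysis \cite{DFH}, and Girsanov's theorem is a familiar tool for mean-field limits \cite{Lac}. The variational properties of the steady states are taken from \cite{LLM,LMR}. Our contribution is the long-time comparison with \eqref{eq:linear}, which transfers these properties to the particles.

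Section \ref{sec:setting} fixes the setting and Section \ref{sec:ass} lists the hypotheses. Theorem \ref{thm:lifetime} is deduced from Theorem \ref{thm:weighted} in Section \ref{sec:lifetime}. Sections \ref{sec:weighted} and \ref{sec:galaxy} contain the proofs of Theorems \ref{thm:weighted} and \ref{thm:galaxy}. Auxiliary lemmas are proved in the appendices.

\section{Casimir constraints and the functional analytic setting}\label{sec:setting}

\subsection{The distance and the set $\cR(f_0)$}
The Fourier variable $\xi$ ranges over $\mathbb{Z}^d\times\R^d$ or $\R^{2d}$. Let $\mathfrak g$ be the probability measure on this group with density proportional to $e^{-|\xi|^2}$. For probability measures on $M$ we set
\begin{equation}\label{eq:dist}
\dd(\mu,\nu)=\int|\widehat\mu(\xi)-\widehat\nu(\xi)|\diff\mathfrak g(\xi),\qquad\widehat\mu(\xi)=\int_Me^{-i\xi\cdot z}\diff\mu(z).
\end{equation}
This distance is translation invariant, metrizes narrow convergence, and is bounded by the $L^1$ distance on densities.

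Let $f_0$ be bounded. A probability measure $g$ belongs to $\cR(f_0)$ if and only if
$$
\int_M\chi\diff g\le s\int_M\chi\diff z+\int_M(f_0-s)_+\diff z\qquad\text{for all }s\ge0,\ \chi\in C_c(M;[0,1]).
$$
Indeed, $s=\|f_0\|_{L^\infty}$ shows that $g$ has a density, and one can then optimize over $\chi$. Hence $\cR(f_0)$ is narrowly closed.

\subsection{Motion in a prescribed field}
\begin{Def}[admissible field]
A field $b:[0,T]\times D\to\R^d$ is \emph{admissible} if it is piecewise continuous in $t$, smooth in $x$, and satisfies $|b|\le\|F\|_{L^\infty}$ and $\Lip b(t,\cdot)\le\Lip F$. For such $b$, we denote by $f^b_t$ the law at time $t$ of the solution to
\begin{equation}\label{eq:test}
\diff X=v(P)\diff t,\qquad\diff P=b(t,X)\diff t+\sigma\diff B
\end{equation}
with initial law $f_0$.
\end{Def}

Every realization of $E^N$ is admissible. The solution of \eqref{eq:linear} is understood as $f^b_t$ evaluated at $b=E^N$.

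\begin{lem}\label{lem:casimir}
For every admissible $b$ we have $f^b_t\in\cR(f_0)$. If $\sigma=0$, then $f^b_t$ is equimeasurable with $f_0$.
\end{lem}
\begin{proof}
Fix the Brownian path. The pair $(X,P-\sigma B)$ solves an ODE with a divergence-free Lipschitz vector field. Its flow preserves volume, so the conditional law of $(X,P)$ is equimeasurable with $f_0$. Averaging over the path and using the convexity of $(\cdot-s)_+$ gives the claim.
\end{proof}

\section{Assumptions on the potential and the initial datum}\label{sec:ass}

\begin{Ass}\label{ass:W}
The potential $W$ is real and even. For some $a\in(0,\frac1{2d}]$, the force $F$ has a bounded holomorphic extension to $\{x\in\mathbb{C}^d:|\operatorname{Im}x|_\infty<3a\}$.
\end{Ass}

\begin{Ass}\label{ass:f}
The probability density $f_0$ is bounded, and $\int_Me^{c_0|p|}f_0\diff z\le2$ for some $c_0>0$.
\end{Ass}

\begin{Ass}\label{ass:galaxy}
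In Theorem \ref{thm:galaxy}, $f_0$ is a continuous, compactly supported, spherically symmetric probability density on $\R^6$ of the form
$$
f_0=\Phi\big(|p|^2/2+W_0\ast\rho_{f_0}(x)\big).
$$
The function $\Phi\ge0$ is continuous. For some $e_0<0$, it vanishes on $[e_0,\infty)$ and is $C^1$ with $\Phi'<0$ on $(-\infty,e_0)$.
\end{Ass}

On the torus, Assumption \ref{ass:W} holds for every even real-analytic potential. Assumption \ref{ass:galaxy} describes the class studied in \cite{LMR}. For the HMF model, the set $\Gamma(f_0)$ can be identified from a function of one variable.

\begin{lem}\label{lem:HMF}
Let $D=\T$ and $W(x)=-\cos x$. Let $f_0=\Phi(k(p)-m_0\cos x)$ satisfy Assumption \ref{ass:f}, with $\Phi$ nonincreasing and $\int_M e^{ix}f_0\diff z=m_0\ge0$. Suppose that $m_0$ is a strict local minimizer on $[0,\infty)$ of
$$
J(m)=\frac{m^2}2+\inf_{g\in\cR(f_0)}\int_M(k(p)-m\cos x)\,g\diff z .
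$$
Then $\Gamma(f_0)$ is the set of spatial translates of $f_0$.
\end{lem}

For Newtonian $k$, the function $J$ is the reduced energy of Lemou, Luz and M\'ehats. They show in \cite[Section 3]{LLM} that $m_0>0$ is a strict local minimizer under the linear stability criterion of Ogawa \cite{Oga}. Their class of profiles includes polytropes and Lynden-Bell distributions.

Analyticity is used through the next lemma. For a configuration $Z\in M^N$, let $E[Z](t,x)$ be the field generated by the solution of \eqref{eq:particles} with $\sigma=0$ which starts from $Z$. Let $D_R=\T^d$ if $D=\T^d$, and $D_R=\{|x|\le R\}$ otherwise.

\begin{lem}[a finite list of fields]\label{lem:list}
There are $c\in(0,1]$ and $C$, depending only on $d$ and $W$, with the following property. For all $N$ and all $U,L,R\ge1$ there is a finite set $\cD\subset M^N$ with
$$
\log\#\cD\le\begin{cases}C\,L^{q+2}&\text{if }D=\T^d,\\ C\,R^dL^{d+2}&\text{if }D=\R^d,\end{cases}
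$$
such that every $Z\in M^N$ with $\max_i|v(p_i)|\le U$ admits $Z'\in\cD$ satisfying
\begin{equation}\label{eq:close}
|E[Z]-E[Z']|\le e^{-L}\quad\text{on }[0,c/U]\times D_R .
\end{equation}
\end{lem}

The bound on $\#\cD$ is independent of $N$. Both lemmas are proved in Appendix \ref{app:technical}.

\section{Proof of Theorem \ref{thm:lifetime}}\label{sec:lifetime}

Let $T=N^\alpha$. For large $N$, Theorem \ref{thm:weighted} applies, and the restrictions on $\alpha$ give $I/N\to0$. We integrate \eqref{eq:fourier} against $\mathfrak g$ and use Lemma \ref{lem:casimir} to obtain
\begin{equation}\label{eq:nearR}
\EE\sup_{t\le T}\dd\big(\mu^N_t,\cR(f_0)\big)\le\EE\sup_{t\le T}\dd(\mu^N_t,f^N_t)\le C\sqrt{I/N}\to0 .
\end{equation}
By the law of large numbers, $\dd(\mu^N_0,f_0)\to0$ and $\cH(\mu^N_0)\to\cH(f_0)$ in probability.

If $\sigma=0$, then $\cH(\mu^N_t)$ is constant. In general, It\^o's formula gives
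$$
\diff\cH(\mu^N_t)=\frac\sigma N\sum_{i=1}^Nv(P_i)\cdot\diff B_i+\frac{\sigma^2}{2N}\sum_{i=1}^N\Delta k(P_i)\diff t .
$$
We have $0\le\Delta k\le d$, $|v|^2\le2k$ and $\sigma^2T\le T/N\to0$. As $W$ is bounded, $\EE\int k\diff\mu^N_t$ is bounded uniformly in $N$ and $t\le T$. Doob's inequality then yields
\begin{equation}\label{eq:energy}
\EE\sup_{t\le T}|\cH(\mu^N_t)-\cH(\mu^N_0)|\le C\big(\sigma\sqrt{T/N}+\sigma^2T\big)\to0 .
\end{equation}
By \eqref{eq:nearR} and \eqref{eq:energy}, for each $\delta>0$ the continuous curve $t\mapsto\mu^N_t$ satisfies the hypotheses of Lemma \ref{lem:confinement} with probability tending to one. That lemma gives the theorem. \qed

\section{The weighted $L^2$ estimate (proof of Theorem \ref{thm:weighted})}\label{sec:weighted}

In this section, constants depend only on $d$, $W$ and $c_0$. Put $A_i=|P_i(0)|+\sup_{t\le T}|B_i(t)|$. Assumption \ref{ass:f}, the Gaussian maximal inequality and $N\le e^T$ show that, for a large constant $C_1$, the event $\Omega_0=\{\max_iA_i\le C_1T\}$ satisfies
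\begin{equation}\label{eq:tails}
\PP(\Omega_0^c)\le N\big(2e^{-c_0C_1T/2}+2d\,e^{-C_1^2T/(8d)}\big)\le e^{-2T}\le N^{-2}.
\end{equation}
In any admissible field, the momentum of the $i$-th particle is at most $A_i+\|F\|_{L^\infty}T$. Hence, on $\Omega_0$, all speeds are bounded by
$$
U=\big(1+(C_1+\|F\|_{L^\infty})\,T\big)^\iota .
$$
Let $n=\lceil UT/c\rceil$ and $\tau=T/n$. Given the set $\cD$ of Lemma \ref{lem:list}, each word $w=(w_0,\dots,w_{n-1})\in\cD^n$ defines a deterministic admissible field
$$
b_w(t,x)=E[w_j](t-j\tau,x),\qquad j\tau\le t<(j+1)\tau,
$$
extended to $t=T$ by continuity. In case (a) we shall choose $L\le CT$ and $R\le CT^2$. In case (b) we shall choose $L=\log(N/\sigma)$. In both cases,
\begin{equation}\label{eq:count}
\log\#(\cD^n)\le CI\qquad\text{and}\qquad\log N\le T\le I .
\end{equation}

\subsection{One deterministic field}
For an admissible $b$ and a path $Y=(Y_1,\dots,Y_N)$ in $M^N$, define
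\begin{gather*}
S_b(t,Y)=\Big|\frac1N\sum_{i=1}^N\psi(Y_i(t))-\int_M\psi f^b_t\diff z\Big|-\lambda\,\cQ_{f^b_t}(\psi),\\
\Delta_b(Y)=\sup_{t\le T}S_b(t,Y)_+ .
\end{gather*}
Our goal is to estimate $\EE\Delta_{E^N}(Z)$. Let $Y^b_i$ solve \eqref{eq:test} with initial datum $Z_i(0)$ and Brownian motion $B_i$.

\begin{lem}\label{lem:frozen}
If $b$ is deterministic and admissible, then
$$
\EE\exp\Big(\frac{\lambda N}2\Delta_b(Y^b)\Big)\le CN^6 .
$$
\end{lem}
\begin{proof}
Since $e^u\le1+u+u^2$ for $|u|\le1$, we have
$$
\EE\,e^{\pm\lambda\psi(Y^b_i(t))}\le\exp\Big(\pm\lambda\int_M\psi f^b_t\diff z+\lambda^2\cQ_{f^b_t}(\psi)\Big).
$$
The processes $Y^b_i$ are independent, so $\EE\,e^{\lambda NS_b(t,Y^b)}\le2$ for each $t$.

To pass to the supremum, let $h=N^{-10}$ and $t_j=jh$. At most $2N^{11}$ of these points lie in $[0,T]$. Let $O_i\in[0,2]$ be the supremum of $|\psi(Y^b_i(t))-\psi(Y^b_i(t_j))|$ over all $j$ and all $t\in[t_j,t_{j+1}]\cap[0,T]$. Then
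$$
O_i\le N\Big(Ch\,(T+A_i)+\max_j\sup_{t_j\le t\le t_{j+1}}|B_i(t)-B_i(t_j)|\Big).
$$
We have $\EE A_i\le CT$. By summing fourth moments, the expectation of the maximum is at most $C(N^{11}h^2)^{1/4}=CN^{-9/4}$. Therefore $\EE O_i\le C/N$, and independence gives
$$
\EE\,e^{\lambda\sum_iO_i}\le(1+4\,\EE O_1)^N\le C .
$$
On each interval of the grid, $\int\psi f^b_t$ differs from its initial value by at most $\EE O_1$, and $\cQ_{f^b_t}(\psi)$ by at most $2\,\EE O_1$. Thus
$$
\sup_{t\le T}S_b(t,Y^b)\le\max_jS_b(t_j,Y^b)+\frac1N\sum_{i=1}^NO_i+3\,\EE O_1 .
$$
By the Cauchy--Schwarz inequality, the exponential moment in the statement is at most $1+C(4N^{11})^{1/2}$.
\end{proof}

\subsection{The Hamiltonian case}
\begin{proof}[Proof of Theorem \ref{thm:weighted} (a)]
Let $G=\{z\in\operatorname{supp}f_0:|p|\le C_1T\}$. By \eqref{eq:tails}, $\int_{G^c}f_0\le N^{-2}$, and on $\Omega_0$ all particles start in $G$ almost surely. In any admissible field, trajectories from $G$ have positions in $D_R$ until time $T$, with $R=CT^2$. Put $\Lambda=1+\Lip F$ and $L=(\Lambda+3)T$.

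On $\Omega_0$, we apply Lemma \ref{lem:list} to each configuration $Z(j\tau)$. This gives a word $w$ such that $|E^N-b_w|\le e^{-L}$ on $[0,T]\times D_R$. By Gr\"onwall's inequality, the flows of these two fields differ on $G$ by at most
$$
Te^{\Lambda T-L}=Te^{-3T}\le N^{-2}.
$$
Let $\varphi$ solve \eqref{eq:dual}, and let $\varphi_w$ solve the same problem with $b_w$ in place of $E^N$. At time zero, they are the compositions of $\psi$ with the two flows. Since $\Lip\psi\le N$, they differ on $G$ by at most $1/N$, for every terminal time $t\le T$. Both are bounded by one. The identities \eqref{eq:duality} and their counterparts for $b_w$ now show that
$$
\Delta_{E^N}(Z)\le\max_{w\in\cD^n}\Delta_{b_w}(Y^{b_w})+\frac CN\qquad\text{on }\Omega_0 .
$$
Outside $\Omega_0$ we use $\Delta_{E^N}(Z)\le2$ and \eqref{eq:tails}. Finally, Jensen's inequality, Lemma \ref{lem:frozen} and \eqref{eq:count} give
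$$
\EE\max_w\Delta_{b_w}(Y^{b_w})\le\frac2{\lambda N}\log\sum_w\EE\exp\Big(\frac{\lambda N}2\Delta_{b_w}(Y^{b_w})\Big)\le\frac{CI}{\lambda N},
$$
which proves \eqref{eq:weighted}.
\end{proof}

\subsection{The case of weak noise}
With noise, we can compare laws instead of trajectories. It is then enough to know the field to a precision somewhat finer than $\sigma$, however large $T$ is.

\begin{proof}[Proof of Theorem \ref{thm:weighted} (b)]
Let $L=\log(N/\sigma)$ and fix an ordering of $\cD$. For a configuration $Z$, let $\pi(Z)$ be the first $Z'\in\cD$ satisfying \eqref{eq:close}, or the first element of $\cD$ if there is none. This map is measurable. For a path $Y$, put $w(Y)=(\pi(Y(j\tau)))_{0\le j<n}$. The field $b_{w(Y)}(t,\cdot)$ depends only on the path up to time $t$.

\smallskip
\noindent\underline{Error in the field.} For the solution $Z$ of \eqref{eq:particles}, set
$$
\mathcal K=\frac1{\sigma^2}\int_0^T\|E^N(t,\cdot)-b_{w(Z)}(t,\cdot)\|^2_{L^\infty}\diff t .
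$$
On $[j\tau,(j+1)\tau)$, compare both fields with $E[Z(j\tau)](t-j\tau,\cdot)$. The first difference is controlled by Lemma \ref{lem:noise}. The second is at most $e^{-L}$ on $\Omega_0$ and at most $2\|F\|_{L^\infty}$ otherwise. Since $e^{-2T}\le e^{-2L}=\sigma^2/N^2$, we get
\begin{equation}\label{eq:K}
\EE\mathcal K\le\frac{CT}{\sigma^2}\Big(\frac{\sigma^2}N+e^{-2L}+e^{-2T}\Big)\le\frac{CT}N .
\end{equation}

\noindent\underline{Change of law.} Let $\widetilde Z$ solve \eqref{eq:particles} with $b_{w(\widetilde Z)}$ in place of $E^N$, using the same initial data and Brownian motions. This process is constructed successively on the intervals $[j\tau,(j+1)\tau]$. The drifts of $Z$ and $\widetilde Z$ differ only in the momenta, by a bounded nonanticipating function of the path. Girsanov's theorem therefore bounds the relative entropy on path space:
\begin{equation}\label{eq:KL}
\KL\big(\operatorname{Law}(Z)\,\|\operatorname{Law}(\widetilde Z)\big)\le\frac N2\,\EE\mathcal K\le CT .
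\end{equation}
Put $\Xi(Y)=\frac{\lambda N}2\Delta_{b_{w(Y)}}(Y)$. On the event $\{w(\widetilde Z)=w\}$, pathwise uniqueness gives $\widetilde Z=Y^{b_w}$. Hence, by Lemma \ref{lem:frozen} and \eqref{eq:count},
$$
\EE\,e^{\Xi(\widetilde Z)}\le\sum_{w\in\cD^n}\EE\exp\Big(\frac{\lambda N}2\Delta_{b_w}(Y^{b_w})\Big)\le e^{CI}.
$$
The entropy inequality bounds $\EE\,\Xi(Z)$ by the sum of \eqref{eq:KL} and $\log\EE\,e^{\Xi(\widetilde Z)}$. Consequently,
\begin{equation}\label{eq:coded}
\EE\Delta_{b_{w(Z)}}(Z)\le\frac{CI}{\lambda N}.
\end{equation}

\noindent\underline{Return to the true field.} Fix a realization of $Z$ and a time $t\le T$. Write $f=f^N_t$ and $g=f^{b_{w(Z)}}_t$. We apply Girsanov's theorem to the single particle \eqref{eq:test} in these two fields, which are now deterministic. Relative entropy decreases under projection and dominates the squared Hellinger distance, so
$$
\theta^2:=\int_M(\sqrt f-\sqrt g)^2\diff z\le\KL(f\|g)\le\frac{\mathcal K}2 .
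$$
As $|\psi|\le1$, we have $\cQ_g(\psi)\le2\cQ_f(\psi)+2\theta^2$. Moreover,
$$
\Big|\int_M\psi(f-g)\diff z\Big|\le\theta\sqrt{2\cQ_f(\psi)+2\cQ_g(\psi)}\le\lambda\big(\cQ_f(\psi)+\cQ_g(\psi)\big)+\frac{\theta^2}{2\lambda}.
$$
Combining these inequalities yields
$$
\Big|\int_M\psi\diff(\mu^N_t-f^N_t)\Big|-5\lambda\,\cQ_{f^N_t}(\psi)\le\Delta_{b_{w(Z)}}(Z)+\frac{3\mathcal K}\lambda .
$$
The right-hand side is nonnegative and independent of $t$. By \eqref{eq:K} and \eqref{eq:coded}, its expectation is at most $CI/(\lambda N)$. Replacing $\lambda$ by $\lambda/5$ proves \eqref{eq:weighted}.
\end{proof}

\section{Energy estimates on $f^N$ and proof of Theorem \ref{thm:galaxy}}\label{sec:galaxy}

We show that $f^N$ solves the Vlasov equation up to a small extra force, so that its energy is almost conserved. Write $\cH_\varepsilon$ for the energy with potential $W_\varepsilon$, and set
$$
K(g)=\int_{\R^6}\frac{|p|^2}2g\diff z,\qquad\phi_g=W_0\ast\rho_g,\qquad\mathcal N(g)=\inf_{y\in\R^3}\|g-f_0(\cdot-y,\cdot)\|_{L^1}.
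$$
For $g$ equimeasurable with $f_0$, the standard interpolation inequalities read
\begin{equation}\label{eq:interp}
\|\rho_g\|_{L^{5/3}}\le CK(g)^{3/5},\qquad\cH_0(g)\ge K(g)-CK(g)^{1/2}.
\end{equation}
Constants in this section depend on $f_0$. We use the following special case of a result of Lemou, M\'ehats and Rapha\"el.

\begin{lem}[{\cite[Proposition 4.1]{LMR}}]\label{lem:LMR}
Under Assumption \ref{ass:galaxy}, there is $\delta_0>0$ with the following property. Let $g_j$ be equimeasurable with $f_0$ and have finite kinetic energy. Suppose that $\limsup_j\cH_0(g_j)\le\cH_0(f_0)$ and that, for all $j$,
\begin{equation}\label{eq:local}
\inf_{y\in\R^3}\Big(\|\phi_{g_j}-\phi_{f_0}(\cdot-y)\|_{L^\infty}+\|\nabla\phi_{g_j}-\nabla\phi_{f_0}(\cdot-y)\|_{L^2}\Big)<\delta_0 .
\end{equation}
Then $\mathcal N(g_j)\to0$.
\end{lem}

\begin{lem}\label{lem:force}
In the setting of Theorem \ref{thm:galaxy}, let $T=N^\alpha$ and
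$$
\beta(t,\cdot)=E^N(t,\cdot)+\nabla W_\varepsilon\ast\rho_{f^N_t},\qquad\eta_N=T\sup_{t\le T}\|\beta(t,\cdot)\|_{L^\infty}.
$$
Then $\EE\eta_N\to0$ and $\EE\sup_{t\le T}\dd(\mu^N_t,f^N_t)\to0$.
\end{lem}
\begin{proof}
The substitution $x=\varepsilon x'$, $p=\varepsilon^{-1/2}p'$, $t=\varepsilon^{3/2}t'$ turns the system into \eqref{eq:particles} with the fixed force
$$
F_1(x)=-\frac{x}{4\pi(1+x\cdot x)^{3/2}}.
$$
This force satisfies Assumption \ref{ass:W} with $a=1/6$. The new time horizon is $T'=T\varepsilon^{-3/2}$, which lies in $[\log N,N]$ for large $N$. The new initial density is supported in $\{|p'|\le C,\ |x'|\le C/\varepsilon\}$, and $C/\varepsilon\le(T')^2$ for large $N$. Thus Theorem \ref{thm:weighted} (a) applies, with $c_0$ independent of $N$ and $I=(T')^{13}$. Put
$$
\delta_N=\sqrt{I/N}=\big(T^{13}\varepsilon^{-39/2}/N\big)^{1/2}\to0 .
$$
The substitution multiplies Lipschitz constants of test functions by at most $\varepsilon^{-1/2}\le N$. Hence \eqref{eq:fourier} holds in both sets of variables, and the second claim follows.

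The function $\Delta W_1=\frac3{4\pi}(1+|x|^2)^{-5/2}$ is integrable together with all its derivatives. Since $|\widehat{F_1}(\xi)|=|\widehat{\Delta W_1}(\xi)|/|\xi|$, we have $\int_{\R^3}(1+|\xi|)|\widehat{F_1}|\diff\xi<\infty$. By Fourier inversion and \eqref{eq:fourier}, the expected supremum of the force error in the new variables is at most $C\delta_N$. Forces scale by $\varepsilon^{-2}$, so
$$
\EE\eta_N\le CT\varepsilon^{-2}\delta_N=C\big(T^{15}\varepsilon^{-47/2}/N\big)^{1/2}.
$$
This tends to zero because $15\alpha+24\gamma<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galaxy}]
The density $f^N_t$ is compactly supported, equimeasurable with $f_0$, and continuous in $t$ with values in $L^1$. Differentiating along characteristics gives
$$
\frac{\diff}{\diff t}\cH_\varepsilon(f^N_t)=\int_{\R^6}p\cdot\beta(t,x)\,f^N_t\diff z .
$$
Let $\overline K=\sup_{t\le T}K(f^N_t)<\infty$. Using \eqref{eq:interp} and $W_0\le W_\varepsilon$, we find
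$$
K(f^N_t)-CK(f^N_t)^{1/2}\le\cH_0(f^N_t)\le\cH_\varepsilon(f^N_t)\le\cH_\varepsilon(f_0)+\eta_N(2\overline K)^{1/2}.
$$
Since $\cH_\varepsilon(f_0)\le K(f_0)$, there is a constant $K_*$ such that $\overline K\le K_*$ on $\{\eta_N\le1\}$. Also, $\cH_\varepsilon(f_0)\to\cH_0(f_0)$ by dominated convergence. By Lemma \ref{lem:force}, for each $\kappa>0$ we therefore have, with probability tending to one,
\begin{equation}\label{eq:good}
K(f^N_t)\le K_*\quad\text{and}\quad\cH_0(f^N_t)\le\cH_0(f_0)+\kappa\qquad\text{for all }t\le T .
\end{equation}

We next check \eqref{eq:local}. For a signed function $\rho$ and $\ell>0$, splitting $W_0$ at $|x|=\ell$ gives
$$
\|W_0\ast\rho\|_{L^\infty}\le C\big(\ell^{1/5}\|\rho\|_{L^{5/3}}+\ell^{-1}\|\rho\|_{L^1}\big).
$$
In addition, $\|\nabla W_0\ast\rho\|_{L^2}^2\le\|W_0\ast\rho\|_{L^\infty}\|\rho\|_{L^1}$. By \eqref{eq:interp}, there is thus $r_0>0$ such that \eqref{eq:local} holds for every $g$ equimeasurable with $f_0$ that satisfies $K(g)\le K_*$ and $\mathcal N(g)\le r_0$.

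Fix $r\in(0,r_0]$. By Lemma \ref{lem:LMR}, there is $\kappa>0$ such that no such $g$ satisfies both $\mathcal N(g)=r$ and $\cH_0(g)\le\cH_0(f_0)+\kappa$. The function $t\mapsto\mathcal N(f^N_t)$ is continuous and starts at zero. On the event \eqref{eq:good}, it must stay below $r$. On that event,
$$
\sup_{t\le T}\inf_{y\in\R^3}\dd\big(\mu^N_t,f_0(\cdot-y,\cdot)\big)\le\sup_{t\le T}\dd(\mu^N_t,f^N_t)+r .
$$
Since $r$ is arbitrarily small, the theorem follows from Lemma \ref{lem:force}.
\end{proof}

\appendix

\section{A confinement lemma}

\begin{lem}\label{lem:confinement}
Let $D=\T^d$ and let Assumptions \ref{ass:W} and \ref{ass:f} hold. For every $\eta>0$ there is $\delta>0$ with the following property. If $(\mu_t)_{0\le t\le T}$ is a narrowly continuous curve of probability measures, with $T$ arbitrary, and
$$
\dd(\mu_0,f_0)\le\delta,\qquad\dd(\mu_t,\cR(f_0))\le\delta,\qquad\cH(\mu_t)\le\cH(f_0)+\delta
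$$
for all $t$, then $\dd(\mu_t,\Gamma(f_0))\le\eta$ for all $t$.
\end{lem}
\begin{proof}
Let $\Sigma_\delta$ be the set of probability measures satisfying the last two inequalities. It is tight because $W$ is bounded and $k(p)\to\infty$ as $|p|\to\infty$. It is closed because $\cH$ is lower semicontinuous. Since $\cR(f_0)$ is closed, the compact sets $\Sigma_\delta$ decrease to $\Sigma(f_0)$ as $\delta\downarrow0$.

In a compact metric space, the component of a point is the intersection of the open and closed sets containing it. By compactness, $\Sigma(f_0)$ therefore has a relatively open and closed subset $S\ni f_0$ which lies within distance $\eta/2$ of $\Gamma(f_0)$. Choose $r\in(0,\eta/2)$ so that the open $r$-neighborhoods of $S$ and of $\Sigma(f_0)\setminus S$ are disjoint. For small $\delta<r$, they cover $\Sigma_\delta$. The curve starts in the first neighborhood and, being continuous, remains there.
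\end{proof}

\section{The effect of noise on short time intervals}

\begin{lem}\label{lem:noise}
Let $D=\T^d$, let Assumption \ref{ass:W} hold, and let $\sigma^2\le1/N$. For $0\le s\le t\le s+1$,
$$
\EE\big\|E^N(t,\cdot)-E[Z(s)](t-s,\cdot)\big\|_{L^\infty}^2\le\frac{C\sigma^2}N .
$$
\end{lem}
\begin{proof}
Let $\overline Z_j(r;Z)=(\overline X_j,\overline P_j)(r;Z)$ be the noiseless solution starting from $Z$. Let $\eta_j$ and $\zeta_j$ be its first and second derivatives with respect to one fixed coordinate of the initial momenta. The first two derivatives of $v$ and $F$ are bounded, so
$$
|\dot\eta_j|\le C|\eta_j|+\frac CN\sum_l|\eta_l|,\qquad
|\dot\zeta_j|\le C\big(|\zeta_j|+|\eta_j|^2\big)+\frac CN\sum_l\big(|\zeta_l|+|\eta_l|^2\big).
$$
Initially $\sum_j|\eta_j|=1$ and $\zeta_j=0$. Summing over $j$ and applying Gr\"onwall's inequality gives $\sum_j(|\eta_j|+|\zeta_j|)\le C$ on $[0,1]$.

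For $\ell\in\mathbb{Z}^d$ and $r\in[s,t]$, put
$$
u_\ell(r,Z)=\frac1N\sum_{j=1}^N\exp\big(-i\ell\cdot\overline X_j(t-r;Z)\big).
$$
The preceding bounds imply $|\nabla_{p_i}u_\ell|+|\Delta_{p_i}u_\ell|\le C(1+|\ell|)^2/N$. The function $u_\ell$ is constant along noiseless trajectories, so It\^o's formula reduces to
$$
u_\ell(t,Z(t))-u_\ell(s,Z(s))=\sigma\sum_i\int_s^t\nabla_{p_i}u_\ell\cdot\diff B_i+\frac{\sigma^2}2\sum_i\int_s^t\Delta_{p_i}u_\ell\diff r .
$$
The $L^2(\PP)$ norm of this expression is at most $C(1+|\ell|)^2(\sigma N^{-1/2}+\sigma^2)$, and $\sigma^2\le\sigma N^{-1/2}$. If $F=\sum_\ell F_\ell e^{i\ell\cdot x}$, the difference of the two fields equals
$$
\sum_\ell F_\ell\,e^{i\ell\cdot x}\big(u_\ell(t,Z(t))-u_\ell(s,Z(s))\big).
$$
The claim follows from Minkowski's inequality, since $\sum_\ell(1+|\ell|)^2|F_\ell|<\infty$.
\end{proof}

\section{Proofs of the lemmas in Section \ref{sec:ass}}\label{app:technical}

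\begin{proof}[Proof of Lemma \ref{lem:HMF}]
We follow the rearrangement argument of \cite{LLM}, adapted to $\cR(f_0)$. Let $h=k(p)-m_0\cos x$ and $g\in\cR(f_0)$. For $r>-m_0$, put $A=\{h<r\}$ and $s=\Phi(r)$. Since $f_0\ge s$ on $A$ and $f_0\le s$ outside $A$,
$$
\int_Ag\le\int_M(g-s)_++s|A|\le\int_M(f_0-s)_++s|A|=\int_Af_0 .
$$
Integrating in $r$ gives $\int hg\ge\int hf_0$. If equality holds, then $h$ has the same law under $g$ and $f_0$, so $\int gf_0=\int f_0^2$. On the other hand, integrating the definition of $\cR(f_0)$ in $s$ gives $\int g^2\le\int f_0^2$. Equality therefore forces $\int(g-f_0)^2\le0$. Thus $f_0$ is the unique minimizer in the definition of $J(m_0)$, and $J(m_0)=\cH(f_0)$.

Now let $g\in\Gamma(f_0)$ and $m(g)=|\int e^{ix}g|$. After a translation, $\int e^{ix}g=m(g)$, and then
\begin{equation}\label{eq:J}
J(m(g))\le\frac{m(g)^2}2+\int_M\big(k-m(g)\cos x\big)g\diff z=\cH(g)\le J(m_0).
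\end{equation}
The set $m(\Gamma(f_0))$ is an interval containing $m_0$. By \eqref{eq:J} and strict local minimality, it equals $\{m_0\}$. Hence equality holds in \eqref{eq:J}, and $g$ is a translate of $f_0$. Conversely, the translates of $f_0$ form a connected subset of $\Sigma(f_0)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:list}]
Let $\max_i|v(p_i)|\le U$, lifting the positions to $\R^d$ if necessary. Consider the closed polydisc of radius $a$ around $Z$ in $\mathbb{C}^{2dN}$. There the differences $x_i-x_j$ have imaginary parts at most $2a$ in each coordinate, and
$$
\operatorname{Re}(1+p_i\cdot p_i)\ge\tfrac34+|\operatorname{Re}p_i|^2 .
$$
For either choice of $k$, the noiseless vector field is thus holomorphic near the polydisc, with every component bounded by $CU$. We apply Cauchy's existence theorem in the maximum norm. For some $c\in(0,1]$ independent of $N$, the solution is holomorphic and stays in the polydisc for complex times $|t|<2c/U$. Hence $E[Z]$ is holomorphic and bounded by $C$ on
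$$
\{|t|<2c/U\}\times\{|\operatorname{Im}x|_\infty<a\}.
$$

Cover $D_R$ by cubes $\{|x-x_0|_\infty\le a/2\}$. This takes at most $C$ cubes on the torus and at most $CR^d$ in the whole space. For each cube, expand $E[Z]$ in powers of the $d+1$ variables $Ut/(2c)$ and $(x-x_0)/a$. All coefficients are bounded by $C$, and on the region of interest all variables have modulus at most $1/2$. Discarding the terms in which some exponent exceeds $m$ causes an error of at most $C2^{-m}$. This is at most $e^{-L}/4$ for a suitable $m\le CL$.

Round the remaining coefficients to a grid of mesh $c'e^{-L}$. Since $\sum_{\nu\in\mathbb{N}_0^{d+1}}2^{-|\nu|}=2^{d+1}$, the additional error is at most $e^{-L}/4$ for a small constant $c'$. For one cube there are at most $CL^{d+1}$ rounded coefficients, each taking at most $e^{CL}$ values. The logarithm of the number of possible lists of coefficients is therefore at most $CL^{d+2}$ per cube. For each list that occurs, over all cubes simultaneously, put one configuration producing it in $\cD$. Two configurations with the same list satisfy \eqref{eq:close}.

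If $W$ is a trigonometric polynomial, then $E[Z]$ is determined by a fixed finite number of Fourier coefficients. Each is a bounded holomorphic function of $t$. The same argument in this one variable gives $\log\#\cD\le CL^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} M.~Antoni and S.~Ruffo. Clustering and relaxation in Hamiltonian long-range dynamics. \emph{Phys. Rev. E} 52, 1995.

\bibitem{BT} J.~Binney and S.~Tremaine. \emph{Galactic Dynamics}, 2nd edition. Princeton University Press, 2008.

\bibitem{BLB} T.~Bodineau and P.~Le Bris. Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas. arXiv:2602.16440, 2026.

\bibitem{BH} W.~Braun and K.~Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. \emph{Comm. Math. Phys.} 56, 1977.

\bibitem{CR1} E.~Caglioti and F.~Rousset. Quasi-stationary states for particle systems in the mean-field limit. \emph{J. Stat. Phys.} 129, 2007.

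\bibitem{CR2} E.~Caglioti and F.~Rousset. Long time estimates in the mean field limit. \emph{Arch. Ration. Mech. Anal.} 190, 2008.

\bibitem{CDR} A.~Campa, T.~Dauxois and S.~Ruffo. Statistical mechanics and dynamics of solvable models with long-range interactions. \emph{Phys. Rep.} 480, 2009.

\bibitem{CS} J.~A. Carrillo and J.~Skrzeczkowski. Convergence and stability results for the particle system in the Stein gradient descent method. arXiv preprint, December 2023.

\bibitem{Dob} R.~L. Dobrushin. Vlasov equations. \emph{Funct. Anal. Appl.} 13, 1979.

\bibitem{DSR} M.~Duerinckx and L.~Saint-Raymond. Lenard--Balescu correction to mean-field theory. \emph{Probab. Math. Phys.} 2, 2021.

\bibitem{DFH} C.~Dwork, V.~Feldman, M.~Hardt, T.~Pitassi, O.~Reingold and A.~Roth. Generalization in adaptive data analysis and holdout reuse. \emph{Advances in Neural Information Processing Systems} 28, 2015.

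\bibitem{HKN} D.~Han-Kwan and T.~T. Nguyen. Instabilities in the mean field limit. \emph{J. Stat. Phys.} 162, 2016.

\bibitem{HJ} M.~Hauray and P.-E. Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48, 2015.

\bibitem{Hol} T.~Holding. Propagation of chaos for H\"older continuous interaction kernels via Glivenko--Cantelli. arXiv:1608.02877, 2016.

\bibitem{KT} A.~N. Kolmogorov and V.~M. Tikhomirov. $\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces. \emph{Uspekhi Mat. Nauk} 14, 1959.

\bibitem{Lac} D.~Lacker. On a strong form of propagation of chaos for McKean--Vlasov equations. \emph{Electron. Commun. Probab.} 23, 2018.

\bibitem{LP} D.~Lazarovici and P.~Pickl. A mean field limit for the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.} 225, 2017.

\bibitem{LLM} M.~Lemou, A.~M. Luz and F.~M\'ehats. Nonlinear stability criteria for the HMF model. \emph{Arch. Ration. Mech. Anal.} 224, 2017. arXiv:1509.08637.

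\bibitem{LMR} M.~Lemou, F.~M\'ehats and P.~Rapha\"el. Orbital stability of spherical galactic models. \emph{Invent. Math.} 187, 2012. arXiv:1007.4095.

\bibitem{Oga} S.~Ogawa. Spectral and formal stability criteria of spatially inhomogeneous stationary solutions to the Vlasov equation for the Hamiltonian mean-field model. \emph{Phys. Rev. E} 87, 2013.

\bibitem{YBBDR} Y.~Y. Yamaguchi, J.~Barr\'e, F.~Bouchet, T.~Dauxois and S.~Ruffo. Stability criteria of the Vlasov equation and quasi-stationary states of the HMF model. \emph{Physica A} 337, 2004.

\end{thebibliography}
\end{document}
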